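# Generic partial indices and a non-abelian Jacobi inversion theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the partial indices of a piecewise constant $n\times n$ matrix function for almost all positions of its jumps, provided there are enough jumps in an explicit Lie-theoretic sense. The answer is topological, and irreducibility is not assumed. Behind it is a theorem valid in every genus: moving the poles of a logarithmic connection with fixed monodromy deforms the underlying principal bundle versally, outside a set whose codimension grows linearly with the number of poles. As an application we prove the Bujokas–Patel conjecture that the syzygy bundles of a general cover of $\mathbb P^1$ of large genus are balanced.

## 1. Introduction

Let $L\subset\mathbb C$ be a smooth, positively oriented Jordan curve around $0$. Let $\Phi:L\to GL_n(\mathbb C)$ be piecewise constant, with jumps at $a_1,\dots,a_m$, and put $M_j=\Phi(a_j-0)\Phi(a_j+0)^{-1}$. Fix $1<p<\infty$. The singular integral operator with symbol $\Phi$ is Fredholm on $L^p$ exactly when
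$$M_j=\exp(-2\pi iE_j),\qquad \operatorname{spec}E_j\subset\{1/p-1<\operatorname{Re}\zeta<1/p\}$$
for some (unique) matrices $E_j$. We assume this. Then there is a factorization $\Phi=\Phi_+\operatorname{diag}(t^{\kappa_1},\dots,t^{\kappa_n})\Phi_-$. The sum of the *partial indices* $\kappa_1\ge\dots\ge\kappa_n$ is $\kappa=\sum\operatorname{tr}E_j$. The problem studied by Ehrhardt and Spitkovsky [ES] is to find the individual $\kappa_i$. Equivalently, one wants the vector bundle underlying the logarithmic connection with given poles, monodromy and exponents.

### 1.1. Previous results

For irreducible monodromy, Bolibruch and [ES] proved $\kappa_i-\kappa_{i+1}\le m-2$. The paper [ES] also shows that already for $(n,m)=(2,4)$ the indices depend on the positions $a_j$, through the monodromy problem for Heun's equation. So an explicit answer can be expected only for general positions.

In rank two the general position is understood, by work of Bolibruch [Bo] on $\mathbb P^1$ and of Heu [He] and Biswas–Heu–Hurtubise [BHH2] in higher genus. Higher rank was taken up in [BHH1]. The strongest general results I know concern a general isomonodromic deformation of an irreducible connection in genus $g$:

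* Landesman and Litt [LL] proved that consecutive Harder–Narasimhan slopes differ by at most $1$, and that the bundle is semistable if $n<2\sqrt{g+1}$. They also showed that semistability can fail.
* Ramirez-Cote [RC] proved parabolic stability for $n<2\sqrt g$, and notes that nothing is known about very stability in rank at least $3$.

On $\mathbb P^1$ these results give only $\kappa_i-\kappa_{i+1}\le1$, which allows $\kappa_1-\kappa_n=n-1$.

### 1.2. New results

Let $C$ be a compact Riemann surface of genus $g$ with $m$ marked points, and $G$ a connected complex Lie group with Lie algebra $\mathfrak g$. By *$G$-data* we mean:

* a representation in $G$ of the fundamental group of the punctured surface, with image $\Gamma$ and local monodromies $M_j$;
* elements $E_j\in\mathfrak g$ with $M_j=\exp(-2\pi iE_j)$ that are *non-resonant*, meaning that $\operatorname{ad}E_j$ has no nonzero integer eigenvalue.

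**Definition.** The *redundancy* $w$ of the data is the least size of a set $J\subset\{1,\dots,m\}$ such that the $\Gamma$-conjugates of the $E_j$ with $j\notin J$ fail to generate the Lie algebra $\mathfrak g$. If $\mathfrak g=0$, put $w=\infty$.

If $G$ is simple and $\Gamma$ is Zariski dense, then $w$ is the number of nonzero $E_j$. If the $E_j$ are all $\Gamma$-conjugate and their conjugates generate $\mathfrak g\neq0$, then $w=m$.

Return to $\Phi$. Let $\mathfrak g\subset\mathfrak{gl}_n$ be generated by the identity and $E_1,\dots,E_m$, and let $G\subset GL_n$ be the corresponding connected Lie subgroup. Multiply $\Phi$ on the right by a constant so that it takes the value $1$. Then $\Phi$ is $G$-valued. Filling each jump with the path $\exp(2\pi isE_j)\Phi(a_j-0)$, $0\le s\le1$, gives a loop $\Phi^\#$ in $G$.

On each component of the group of Hölder loops in $G$, the partial indices are constant on a dense open set (see §5). We call these the *generic indices* of the corresponding class in $\pi_1(G)$.

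**Theorem A.** *Suppose that the induced $G/\mathbb C^*$-data have redundancy $w\ge n^4/2$. Fix the values of $\Phi$. For all positions $(a_1,\dots,a_m)$ on $L$ outside a closed set of measure zero, the partial indices of $\Phi$ are the generic indices of $[\Phi^\#]\in\pi_1(G)$.*

*If $M_1,\dots,M_m$ have no common proper nonzero invariant subspace, then $G$ is reductive, and these indices are the weights on $\mathbb C^n$ of the minuscule cocharacter in the class $[\Phi^\#]$.*

Here a cocharacter $\chi$ is *minuscule* if $\langle\alpha,\chi\rangle\in\{0,\pm1\}$ for every root $\alpha$. Each class in $\pi_1(G)$ contains exactly one, up to conjugacy. Two examples:

* If $\mathfrak g=\mathfrak{gl}_n$, then $\kappa_i=\lfloor(\kappa+n-i)/n\rfloor$. So the indices are stable in the sense of Gohberg–Krein and Bojarski, and the operator is invertible if $\kappa=0$.
* If the jumps generate a dense subgroup of $SO_3(\mathbb R)$ and $p=2$, then $\Phi^\#$ is the geodesic polygon through the values of $\Phi$. The indices are $(0,0,0)$ if this polygon is contractible, and $(1,0,-1)$ otherwise.

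Now take arbitrary $G$-data on a fixed curve $C$, and let the marked points $a=(a_j)$ vary in a polydisc $T$ of dimension $m$. We get a family of holomorphic $G$-bundles $P_a$ (§2). Let $\Sigma\subset T$ be the analytic set where the Kodaira–Spencer map $\mathbb C^m\to H^1(C,\operatorname{ad}P_a)$ is not surjective.

**Theorem B.** *Let $G$ be connected reductive of dimension $d\geq 1$, and put*
$$N(c)=c+\max\Big\{0,\ (2g-2)d+(c+1)\tfrac{d(d-1)}2\Big\}.$$
*If $c\ge0$ and $w>N(c)$, then $\Sigma$ has codimension greater than $c$.*

For $G=\mathbb C^*$, trivial monodromy and $E_j=1$, the map $a\mapsto P_a$ is the Abel–Jacobi map. So Theorem B is a non-abelian form of infinitesimal Jacobi inversion.

**Corollary C.** *In the setting of Theorem B:*

1. *If $w>N(0)$, every nonempty Zariski-open condition on $G$-bundles of the given topological type holds for $P_a$, for $a$ outside a proper analytic subset of $T$.*
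2. *Let $P'$ be a $G$-bundle and $u=h^1(\operatorname{ad}P')$. If $w>N(u)$, every component of $\{a:P_a\cong P'\}$ has codimension exactly $u$.*

For example, take a non-resonant connection of rank $n$ whose monodromy is Zariski dense in $PGL_n$, with more than $N(0)$ nonscalar local monodromies, where $d=n^2-1$. If $g\ge2$, its bundle becomes stable and very stable [La] after moving only the poles. If $g=0$, more than $(n^2-1)(n^2-6)/2$ nonscalar jumps suffice for generically stable indices.

The last theorem concerns finite monodromy. Let $X\to\mathbb P^1$ be a simply branched cover of degree $k$ and genus $h$, with $m=2h+2k-2$ branch points. Each partition $\lambda$ of $k$ gives a representation $V_\lambda$ of $S_k$ and a bundle $\mathcal E_\lambda$ of rank $\dim V_\lambda$ on $\mathbb P^1$ [CVZ]. A bundle on $\mathbb P^1$ is *balanced* if the degrees of its summands differ by at most $1$.

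Bujokas and Patel [BP, Conjecture A] conjectured that all syzygy bundles in the relative canonical resolution of a general cover are balanced when $h\gg k$. They proved this for the first syzygy bundle, and for $h\equiv1\pmod k$. Castryck, Vermeulen and Zhao [CVZ] asked when $\mathcal E_\lambda$ is balanced for a general cover.

**Theorem D.**

1. *If $\lambda$ is not a hook and $m\ge\frac12(\dim V_\lambda)^4$, then $\mathcal E_\lambda$ is balanced for a general cover. In particular, the Bujokas–Patel conjecture is true.*
2. *Fix $C$, $k\ge3$ and $u\geq0$, and let $m>N(u)$, where $d=(k-1)^2$. Consider the Hurwitz space of simply branched degree $k$ covers of $C$ with monodromy $S_k$ and $m$ branch points. If $h^1(\operatorname{End}V)=u$, every component of the locus with Tschirnhausen bundle $V$ has codimension $u$.*

For hooks, $\mathcal E_\lambda$ is an exterior power of $\mathcal E_{(k-1,1)}$ [CVZ], which is generically balanced [Ba]. So for large genus the generic splitting type of every $\mathcal E_\lambda$ is now known. Concerning (2), Deopurkar and Patel [DP] constructed one component of the expected codimension and asked whether all components have it.

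### 1.3. Limits and method

The theorems do not decide individual special positions, nor cases of small redundancy such as $n=m=3$. I do not claim that $n^4/2$ is optimal. The threshold must, however, tend to infinity with $n$ (Remark 9).

The new observation is that the cokernel of the Kodaira–Spencer map is $H^1$ of a bundle $W$ of large degree *which itself varies isomonodromically*. We bound the gaps between its slopes by the Grauert–Mülich argument; Lemma 2 is a variant of the gap bound of [LL]. A large gap then produces a proper Lie subalgebra containing almost all the $E_j$. Closing a subbundle under brackets by comparing slopes is a device familiar from Atiyah–Bott and Miyaoka. The use of Kempf's parabolic subgroup follows [RR].

## 2. The family and the bundle $W$

Choose disjoint coordinate discs $\Delta_j$ centred at the marked points, and smaller concentric discs $\Delta_j'$. Put $T=\prod\Delta_j'$, and fix a base point $z_0$ outside the $\Delta_j$. Let $D_j=\{z=a_j\}\subset C\times T$, $D=\sum D_j$, and $\partial_j=\partial/\partial a_j$. Near $D_j$ we write $x=z-a_j$.

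Over $(C\setminus\bigcup\overline{\Delta'_j})\times T$ take the flat $G$-bundle of the given representation. Over $\Delta_j\times T$ take the trivial bundle with the connection
$$\nabla=d-E_j\,d\log x,$$
whose flat frame is $x^{E_j}$. The monodromies agree on the overlaps, so matching flat frames glues these pieces. The result is a $G$-bundle $P$ on $C\times T$ with a flat logarithmic connection. We write $P_a$ for its restriction to $C\times\{a\}$, and likewise for other bundles.

The bundle $P_a$ is obtained from $P_0$ by regluing with the functions $(1-a_j/z)^{E_j}$. Hence, up to sign, the Kodaira–Spencer class of $\partial_j$ is the class of the principal part $E_j/x$.

Define $W\supset\operatorname{ad}P$ by adjoining the section $E_j/x$ along $D_j$, for each $j$.

**Lemma 1.** *$W$ is a vector bundle, and $\nabla$ is a logarithmic connection on it. Moreover,*
$$\deg W_a=\deg\operatorname{ad}P_a+\#\{j:E_j\ne0\},$$
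*and the cokernel of the Kodaira–Spencer map at $a$ is $H^1(C,W_a)$.*

*Proof.* If $E_j\neq0$, extend it to a basis $E_j,e_2,\dots,e_d$ of $\mathfrak g$. Then $E_j/x,e_2,\dots,e_d$ is a local frame of $W$. Since $[E_j,E_j]=0$,
$$\nabla(E_j/x)=-(E_j/x)\,d\log x,\qquad \nabla e_i=-[E_j,e_i]\,d\log x .$$
So $\nabla$ is logarithmic on $W$. The other claims follow from the sequence
$$0\to\operatorname{ad}P_a\to W_a\to\bigoplus_{E_j\ne0}\mathbb C_{a_j}\to0,$$
whose connecting map sends the $j$-th generator to the class of $E_j/x$. ∎

Thus $\Sigma=\{a:H^1(W_a)\ne0\}$.

## 3. Subbundles that are flat along a submanifold

Let $Z\subset T$ be a locally closed complex submanifold of codimension $c$. To *shrink* $Z$ is to replace it by a nonempty connected open subset. After shrinking we may assume the following.

* $Z$ is a graph over $m-c$ of the coordinates. Its tangent bundle then has a frame of vector fields, each involving at most $c+1$ of the $\partial_j$.
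* Each $a_j$ is either constant on $Z$ or has nowhere vanishing differential. We call $j$ *frozen* or *moving* accordingly. At most $c$ indices are frozen.
* For any given vector bundle on $C\times Z$, the fibrewise Harder–Narasimhan (HN) filtrations form a filtration by holomorphic subbundles.

For the last point, the family is locally pulled back from an algebraic family over a Quot scheme. The base of that family has a finite stratification on whose strata the relative HN filtration exists [HL, §2.3].

Let $V$ be a vector bundle on $C\times T$ with a flat connection logarithmic along $D$. A subbundle of $V|_{C\times Z}$ is *$Z$-flat* if, away from $D$, it is preserved by $\nabla_v$ for every vector field $v$ on $Z$. Here $v$ is lifted to $C\times Z$ with zero component along $C$.

**Lemma 2.** *An HN step $F\subset V|_{C\times Z}$ with $\mu_{\min}(F_a)>\mu_{\max}(V_a/F_a)+c+1$ is $Z$-flat.*

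*Proof.* Let $v$ be a member of the above frame, and let $D_v$ be the sum of those $D_j$ for which $\partial_j$ occurs in $v$. Then $\nabla_v$ induces an $\mathcal O$-linear map $F\to(V/F)(D_v)$. Since $D_v$ has degree at most $c+1$ on each fibre, the slope inequality forces this map to vanish. ∎

**Lemma 3.** *Let $\mathcal H\subset\operatorname{ad}P|_{C\times Z}$ be a $Z$-flat subbundle. Let $a\in Z$, and let $\mathfrak h\subset\mathfrak g$ be the fibre of $\mathcal H$ at $(z_0,a)$. Suppose $j$ is moving.*

1. *Every $\Gamma$-conjugate of $M_j$ preserves $\mathfrak h$.*
2. *If $E_j$ lies in $\mathcal H$ along $D_j$, then $\mathfrak h$ contains every $\Gamma$-conjugate of $E_j$.*

*Proof.* Choose a small holomorphic curve in $Z$ through $a$, parametrized by its $j$-th coordinate. Fix $z\ne a_j$ close to $a_j$, and restrict $\mathcal H$ to the product of $\{z\}$ with this curve. In the trivialization over $\Delta_j$ we get a holomorphic family of subspaces $f(x)\subset\mathfrak g$, where $x$ ranges over a disc containing $0$ and $z-a_j$.

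By $Z$-flatness, $x^{-\operatorname{ad}E_j}f(x)$ is locally constant for $x\ne0$. Since $f$ is single-valued, $f(x)$ is preserved by $\operatorname{Ad}M_j$. By continuity this also holds at $x=0$.

Let $\mathfrak g^0$ be the generalized $1$-eigenspace of $\operatorname{Ad}M_j$. The spectral projection onto $\mathfrak g^0$ preserves each $f(x)$, so the spaces $f^0(x)=f(x)\cap\mathfrak g^0$ form a subbundle over the whole disc. By non-resonance, $\operatorname{ad}E_j$ is nilpotent on $\mathfrak g^0$, hence is a polynomial in $\operatorname{Ad}M_j$ there. It therefore preserves $f^0(x)$, and so $f^0(x)$ is independent of $x$. As $E_j\in\mathfrak g^0$, the condition $E_j\in f(0)$ implies $E_j\in f(x)$ for all $x$.

Now fix $a$, and trivialize $\operatorname{ad}P_a$ flatly on the universal cover of the punctured curve. Then $\mathcal H_a$ becomes a holomorphic map to a Grassmannian of $\mathfrak g$. Let $\gamma\in\Gamma$. By what we have just shown, on a suitable lift of a punctured neighbourhood of $a_j$ the values of this map are preserved by $\gamma M_j\gamma^{-1}$. In case (2) they also contain $\operatorname{Ad}(\gamma)E_j$. By the identity theorem the same holds everywhere. ∎

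**Lemma 4.** *If $G$ is reductive and $c<w$, every $Z$-flat subbundle $\mathcal H\subset\operatorname{ad}P|_{C\times Z}$ has $\deg\mathcal H_a\le0$.*

*Proof.* We may assume $\mathfrak h\neq0$. Let $\omega\in\bigwedge^{\dim\mathfrak h}\mathfrak g$ be a Plücker vector of $\mathfrak h$. Suppose some homogeneous $G$-invariant polynomial of degree $l>0$ is nonzero at $\omega$. It defines a nonzero section of $(\det\mathcal H_a)^{-l}$, so $\deg\mathcal H_a\le0$.

Otherwise $\omega$ is unstable. By Kempf's theorem [Ke], the stabilizer of the line $\mathbb C\omega$ lies in the parabolic subgroup $R$ attached to an optimal destabilizing cocharacter. This subgroup is proper, because the centre of $G$ fixes $\omega$. By Lemma 3, $R$ contains all $\Gamma$-conjugates of the moving $M_j$.

We claim that if $E$ is non-resonant and $M=\exp(-2\pi iE)\in R$, then $E\in\operatorname{Lie}R$. Write the Jordan decomposition as $E=E_s+E_n$. Both Jordan components of $M$ lie in $R$. The unipotent one gives $E_n\in\operatorname{Lie}R$. The semisimple one, $\exp(-2\pi iE_s)$, lies in a maximal torus of $R$, whose Lie algebra $\mathfrak t$ is a Cartan subalgebra of $\mathfrak g$. It acts trivially on $\mathfrak t$, so non-resonance gives $[E_s,\mathfrak t]=0$. Hence $E_s\in\mathfrak t$, which proves the claim.

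So $\operatorname{Lie}R$ contains all conjugates of the moving $E_j$. Fewer than $w$ indices are frozen, so these conjugates generate $\mathfrak g$. This is a contradiction. ∎

## 4. Proof of Theorem B

**Proposition 5.** *Let $G$ be reductive, and let $Z\subset\Sigma$ be a submanifold of codimension $c$ in $T$. After shrinking $Z$, there are a $Z$-flat HN step $F\subset W|_{C\times Z}$ (possibly zero) of corank $q\ge1$ and a set $J\subset\{1,\dots,m\}$ such that:*

1. *$H^1(F_a)=0$ for $a\in Z$.*
2. *$\mathcal H=F\cap\operatorname{ad}P$ is a subbundle of Lie subalgebras of $\operatorname{ad}P$. Its fibre $\mathfrak h$ at $(z_0,a)$ contains all $\Gamma$-conjugates of $E_j$ for every moving $j\notin J$.*
3. *$|J|\le\deg\mathcal H_a+(2g-2)q+(c+1)q(q-1)/2$.*

*Proof.* **Choice of $F$.** Let $\mu_1>\dots>\mu_s$ be the HN slopes of $W_a$. A semistable bundle of slope greater than $2g-2$ has no $H^1$, so $\mu_s\le2g-2$. Let $i<s$ be the largest index with
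$$\mu_i>2g-2\quad\text{and}\quad\mu_i-\mu_{i+1}>c+1,$$
and let $F$ be the $i$-th HN step. If there is no such index, put $F=0$. Then (1) holds, and $F$ is $Z$-flat by Lemma 2.

Put $Q=W/F$, and list its slopes with multiplicity as $\nu_1\le\dots\le\nu_q$. By the choice of $F$, we have $\nu_1\le2g-2$ and $\nu_{l+1}\le\max(2g-2,\nu_l+c+1)$. Thus $\nu_l\le2g-2+(l-1)(c+1)$, and
$$\deg Q_a\le(2g-2)q+(c+1)q(q-1)/2.\tag{$*$}$$

**Local structure.** For $E_j\ne0$, consider the map from $F$ to the summand $\mathcal O_{D_j}$ of $W/\operatorname{ad}P$. After shrinking $Z$, it is either surjective or zero. Let $S$ and $J$ be the respective sets of indices.

For $j\notin S$ we have $F=\mathcal H$ near $D_j$. This is a subbundle of $\operatorname{ad}P$ there, because it is one of $W$.

For $j\in S$, the bundle $F$ has a local frame
$$E_j/x+\eta,\ h_2,\ \dots,\ h_r,$$
where $\eta$ and the $h_l$ are holomorphic sections of $\operatorname{ad}P$. Then $\mathcal H$ has the frame $E_j+x\eta,h_2,\dots,h_r$. These sections stay independent in $\operatorname{ad}P|_{D_j}$, because $E_j\neq0$ maps to zero in $W|_{D_j}$ while the $h_l$ are independent there.

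So $\mathcal H$ is a $Z$-flat subbundle, and it contains $E_j$ along $D_j$ for $j\in S$. Lemma 3 now gives the second sentence of (2). Also $\deg F_a=\deg\mathcal H_a+|S|$. Since $G$ is reductive, $\deg W_a=|S|+|J|$. Hence $\deg Q_a=|J|-\deg\mathcal H_a$, and $(*)$ gives (3).

**Closure under brackets.** Assume $F\ne0$. Away from $D$ the Lie bracket defines a map $\beta:\bigwedge^2F\to Q$. The frames above show that $\beta$ has at most simple poles, only along the $D_j$ with $j\in S$, and that these come from the terms $[E_j,h_l]/x$.

Suppose $j\in S$ is moving. Choose a vector field $v$ on $Z$ with $v(a_j)=1$. Away from $D$, the section
$$\nabla_vh_l=v(h_l)+[E_j,h_l]/x$$
lies in $F$. So $[E_j,h_l]/x$ has the same image in $Q$ as the holomorphic section $-v(h_l)$. Thus $\beta$ has no pole along $D_j$.

On each fibre, $\beta$ therefore maps $\bigwedge^2F_a$ to a twist of $Q_a$ by a divisor of degree at most $c$. The slopes of this twist are at most $\mu_{i+1}+c$. The slopes of $\bigwedge^2F_a$ are at least $2\mu_i$, since tensor products of semistable bundles are semistable.

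Now $\mu_i\ge-1$. Indeed, $\mu_i$ is positive if $g\ge1$, and is an integer greater than $-2$ if $g=0$. Hence
$$2\mu_i\ge\mu_i-1>\mu_{i+1}+c,$$
and $\beta=0$. ∎

*Proof of Theorem B.* The function $N$ is increasing. So it suffices to show that $w\le N(c)$ whenever $\Sigma$ has a component of codimension $c$. This is clear if $c\ge w$, so assume $c<w$.

Apply Proposition 5 to a smooth open piece $Z$ of the component. The subalgebra $\mathfrak h$ is proper, and it contains the conjugates of $E_j$ for all but at most $|J|+c$ indices. Hence $w\le|J|+c$. By Lemma 4 and Proposition 5(3),
$$w\le c+(2g-2)q+(c+1)q(q-1)/2 .$$
The right side is convex in $q\in[0,d]$, so it is at most $N(c)$. ∎

*Proof of Corollary C.* The stack of $G$-bundles of a given topological type is smooth and irreducible. The classifying map from $T$ is a submersion off $\Sigma$. If $w>N(0)$, then $\Sigma\ne T$, so the preimage of a proper closed substack is a proper analytic subset. This proves (1).

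The isomorphism class of $P'$ is a smooth locally closed substack of codimension $u$. So every component of its preimage has codimension at most $u$. By Theorem B no such component lies in $\Sigma$. Each therefore has codimension exactly $u$. ∎

## 5. Proof of Theorem A

Here $C=\mathbb P^1$ and $G\subset GL_n$ is as in Theorem A. Centre $T$ at any position of the jumps, and let $V$ be the rank $n$ bundle associated with $P$.

### 5.1. Translation into bundles

By [ES, Theorems 3.2 and 3.4], the partial indices are characterized by the existence of a system with monodromy $(M_j)$ whose fundamental matrix has the following form. It is $A_j(z)(z-a_j)^{E_j}$ near $a_j$, and $\operatorname{diag}(z^{\kappa_i})A_\infty(z)$ near $\infty$, with $A_j$ and $A_\infty$ holomorphic and invertible. This says exactly that
$$V_a\cong\mathcal O(\kappa_1)\oplus\dots\oplus\mathcal O(\kappa_n).$$

The topological type of $P_a$ is $[\Phi^\#]$. To see this, take flat frames $Y_\pm$ on the two sides of $L$ with $Y_+^{-1}Y_-=\Phi$. Near $a_j$ they are $x^{E_j}$ and $x^{E_j}\Phi(a_j-0)$, with branches agreeing on the incoming arc. Redefine them on the two halves of a small disc about $a_j$, by retracting each half onto its circular boundary arc. The new frames are continuous. As one crosses the disc along $L$, the arguments of the two branches move apart from $0$ to $2\pi$. So the transition function is $\Phi^\#$.

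Let $LG$ be the complex Banach Lie group of loops $S^1\to G$ of a fixed Hölder class. Its components correspond to $\pi_1(G)$. A loop $\gamma$ defines a vector bundle $V_\gamma$ whose splitting type is the list of partial indices of $\gamma$.

For each $l$, the number $h^0(V_\gamma(l))$ is the kernel dimension in a holomorphic family of Fredholm operators. On each component it is therefore minimal off a nowhere dense analytic set. Locally only finitely many $l$ matter. So the splitting type is constant on a dense open subset of the component, which justifies the term *generic indices*.

The same argument shows that the splitting type of $V_a$ is constant off a proper analytic subset of $T$. Such a subset meets $L^m$ in a closed null set, by Fubini's theorem and induction on $m$. So the first assertion of Theorem A follows from the next claim.

**Claim.** *There is a nonempty open set $Z\subset T$ such that, for $a\in Z$, the splitting type is constant in a neighbourhood in $LG$ of a clutching loop of $P_a$.*

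### 5.2. Two lemmas

**Lemma 6.** *Let $Z\subset T$ be open. A $Z$-flat HN step $F$ of a bundle $U$ with flat logarithmic connection on $\mathbb P^1\times Z$ is preserved by the whole connection.*

*Proof.* The vector field $\xi=\partial_z+\sum\partial_j$ is holomorphic on $\mathbb P^1\times Z$ and tangent to $D$. So $\nabla_\xi$ induces an $\mathcal O$-linear map $F\to U/F$, which vanishes by slopes. Hence $F$ is preserved by $\nabla_{\partial_z}=\nabla_\xi-\sum\nabla_{\partial_j}$. ∎

**Lemma 7.** *Let $H$ be a connected linear complex Lie group. Let $a\mapsto\gamma_a\in LH$ be clutching loops, holomorphic in $a$, for a family of $H$-bundles over $Z$. Suppose the Kodaira–Spencer map is surjective at $a$. Then every loop near $\gamma_a$ defines the same bundle as some $\gamma_{a'}$ with $a'\in Z$.*

*Proof.* Consider the map $(a',h_+,h_-)\mapsto h_+\gamma_{a'}h_-$, where $h_\pm\in LH$ extend holomorphically to the two hemispheres. At $(a,1,1)$, its derivative in $(h_+,h_-)$ has as cokernel $H^1$ of the adjoint bundle. Its derivative in $a'$ induces the Kodaira–Spencer map to this cokernel. So the full derivative is onto. By the Lyusternik–Graves open mapping theorem, the image contains a neighbourhood of $\gamma_a$. ∎

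### 5.3. Proof of the Claim

Take an open set $Z\subset T$ as in §3. Thus $c=0$ and every index is moving.

**Step 1: reduction to blocks.** Keep those HN steps of $V$ at which the slope drops by at least $2$. By Lemmas 2 and 6 they are flat, so they correspond to $\Gamma$-invariant subspaces of $\mathbb C^n$. By non-resonance, $E_j$ is a polynomial in $M_j$, so these subspaces are $G$-invariant.

We obtain a $G$-invariant flag in $\mathbb C^n$. Call the bundles associated with its graded pieces *blocks*. In a block of rank $r$, the degrees of the summands differ by at most $r-1$.

**Step 2: each block is versal for a suitable group.** Let $B$ be a block of rank $r\ge2$, and put $d=r^2-1$. We show that, after shrinking $Z$, there is a connected Lie subgroup $H\subset PGL_r$ with two properties: it contains the image of $G$, and the induced family of $H$-bundles has surjective Kodaira–Spencer map on $Z$.

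Consider the induced $PGL_r$-data. If their Kodaira–Spencer map is generically surjective, take $H=PGL_r$. Otherwise apply Proposition 5 to them. Every summand of the adjoint bundle $\operatorname{End}^0B_a$ has degree at most $r-1\le d/2$. So
$$|J|\le(r-1)(d-q)+\frac{q(q-5)}2\le\frac{d(d-q)}2+\frac{qd}2=\frac{d^2}2<\frac{n^4}2\le w.$$
By the definition of $w$, the subalgebra $\mathfrak h\subset\mathfrak{pgl}_r$ contains the image of $\mathfrak g$. Let $H$ be the corresponding connected Lie subgroup.

By Lemma 6, $F$ and $\mathcal H$ are flat. Hence $\mathcal H$ is the adjoint bundle of the induced $H$-bundle, because the two subbundles agree away from $D$. In particular, $\mathcal H$ contains the local sections $E_j$. Since $F$ is saturated in $W$, it contains all the $E_j/x$. So $F$ is the bundle of Lemma 1 for the $H$-data. As $H^1(F_a)=0$, the Kodaira–Spencer map for $H$ is surjective.

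**Step 3: conclusion.** Fix $a\in Z$. By Grauert's Oka principle, we can choose clutching loops $\gamma_{a'}\in LG$ for $P_{a'}$, holomorphic in $a'$ near $a$. Let $\gamma\in LG$ be close to $\gamma_a$.

The $G$-invariant flag filters $V_\gamma$. By Step 2 and Lemma 7, each block of $V_\gamma$ has the same projectivization as the corresponding block of some $V_{a'}$ with $a'\in Z$. It also has the same degree, hence the same splitting type. For blocks of rank one the degree suffices.

The slopes decrease from each block to the next, so all extensions between the blocks split. Thus $V_\gamma\cong V_a$, and the Claim is proved.

Finally, suppose the $M_j$ act irreducibly. Then so does $\mathfrak g$. It is therefore the sum of the scalars and a semisimple algebra, and $G$ is reductive. Let $\chi$ be the minuscule cocharacter in $[\Phi^\#]$. The adjoint bundle of the loop $\chi$ is a sum of copies of $\mathcal O(-1)$, $\mathcal O$ and $\mathcal O(1)$, so its $H^1$ vanishes. By Lemma 7, with $Z$ a point, all nearby loops define the same bundle. So the weights of $\chi$ are the generic indices. ∎

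## 6. Branched covers

Let $\bar\varphi:\bar X\to C$ be the Galois closure of a simply branched cover with monodromy $S_k$. Then $\mathcal E_\lambda=(\bar\varphi_*\mathcal O\otimes V_\lambda)^{S_k}$. At a branch point with monodromy $t$, this bundle is generated by the flat sections fixed by $t$, together with $x^{1/2}$ times those negated by $t$. So it is the bundle of §2 for
$$M_j=t_j,\qquad E_j=(t_j-1)/4,$$
where the $t_j$ are transpositions acting on $V_\lambda$. The eigenvalues $0$ and $-1/2$ lie in the strip of §1 for any $p>2$. All the $E_j$ are conjugate under $\Gamma$, and the branch points are local coordinates on the Hurwitz space.

We use Marin's description of the Lie algebra generated by the transpositions.

**Theorem** ([Ma, Theorem A and §4.2]). *Let $\mathfrak g\subset\mathfrak{gl}(V_\lambda)$ be generated by the identity and all transpositions.*

* *If $\lambda=(k-1,1)$, or if $\lambda$ is neither a hook nor self-conjugate, then $\mathfrak g=\mathfrak{gl}(V_\lambda)$.*
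* *If $\lambda$ is self-conjugate and not a hook, then $\mathfrak g$ is the sum of the scalars and the Lie algebra of a nondegenerate bilinear form satisfying $(sv,sv')=\operatorname{sgn}(s)(v,v')$ for $s\in S_k$. Let $b$ be the number of diagonal boxes of $\lambda$. The form is symmetric if $b\equiv k\pmod4$, and alternating otherwise.*

In the orthogonal case the minuscule cocharacter could have weights $(l+1,l,\dots,l,l-1)$, which is not balanced. The next lemma will rule this out.

**Lemma 8.** *If $\lambda$ is self-conjugate, is not a hook, and has $b\equiv k\pmod 4$, then $4$ divides $\dim V_\lambda$.*

*Proof.* Let $\nu_i$ be the number of hook lengths of $\lambda$ divisible by $2^i$. This is also the number of rim hooks of length $2^i$ that one removes to reach the $2^i$-core [JK, §2.7]. By the hook length formula,
$$v_2(\dim V_\lambda)=\sum_{i\ge1}\big(\lfloor k/2^i\rfloor-\nu_i\big),$$
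and every term is nonnegative. Diagonal hook lengths are odd and the others occur in pairs, so every $\nu_i$ is even. The $i$-th term therefore has the parity of the $i$-th binary digit of $k$.

Suppose the sum is at most $1$. Since $k\ge4$, we get $k=2^e+\varepsilon$ with $e\ge2$ and $\varepsilon\in\{0,1\}$. The term $i=e$ is positive, so the term $i=e-1$ vanishes. Thus $\nu_{e-1}=2$, and $\lambda$ arises from a partition of $\varepsilon$ by adding two rim hooks.

A rim hook contains at most one diagonal box, so $\varepsilon\le b\le\varepsilon+2$. Since $b\equiv\varepsilon\pmod4$, we get $b\le1$. Then $\lambda$ is a hook, a contradiction. ∎

*Proof of Theorem D.* (1) The Hurwitz space is irreducible, and balancedness is an open condition. So one cover with $\mathcal E_\lambda$ balanced suffices. Since $m/2\ge k-1$, we may take a monodromy tuple of the form
$$(t_1,t_1,t_2,t_2,\dots,t_{m/2},t_{m/2})$$
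generating $S_k$. Its redundancy is $m$. By Theorem A, for general branch points the splitting type of $\mathcal E_\lambda$ is given by a minuscule cocharacter of $G$.

If $G$ is the general linear group or the group of symplectic similitudes, any difference of two distinct weights of $V_\lambda$ is a root. So $\mathcal E_\lambda$ is balanced.

In the orthogonal case, $\dim V_\lambda=2r$ with $r$ even, by Lemma 8. The loop $\Phi^\#$ is the concatenation of the $m/2$ loops $\exp(2\pi is(t_l-1)/4)$, $0\le s\le2$. These are cocharacters, conjugate to one another in the connected group $G$.

The two eigenspaces of a transposition are isotropic, so both have dimension $r$. Each of these cocharacters therefore maps to a coweight $\sigma=(\pm\frac12,\dots,\pm\frac12)$ of $PSO_{2r}$. Since $r$ is even, $2\sigma$ has even coordinate sum and lies in the coroot lattice. So the class of $\Phi^\#$ in $\pi_1(PSO_{2r})$ is that of $0$ or of $\sigma$. Both coweights are minuscule, and both give weights on $V_\lambda$ differing by at most $1$. Hence $\mathcal E_\lambda$ is balanced.

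By the main theorem of [CVZ], the $i$-th syzygy bundle, for $1\le i\le k-3$, has the splitting type of the dual of $\mathcal E_\lambda$ with $\lambda=(k-i-1,2,1^{i-1})$. This partition is not a hook. The last syzygy bundle has rank one. The Bujokas–Patel conjecture follows.

(2) The Tschirnhausen bundle is dual to $\mathcal E_{(k-1,1)}$. By Marin's theorem, the elements $(t-1)/4$ generate a Lie algebra containing $\mathfrak{sl}_{k-1}$. They have nonzero trace, so they generate $\mathfrak{gl}_{k-1}$. Thus $w=m$ for $G=GL_{k-1}$, and Corollary C(2) applies. ∎

**Remark 9.** Bopp and Hoff [BH] show that the first syzygy bundle of a general cover is unbalanced when $k\ge8$ and $h=2k-3$. In our terms, this case has $n=k(k-3)/2$, $\mathfrak g=\mathfrak{gl}_n$ and $w=6k-8$. So the threshold in Theorem A must grow at least like $\sqrt n$.

Now tensor one such example with Zariski-dense rank two data of degree zero, having arbitrarily many jumps at other points. The result is irreducible and generically unbalanced, although its minuscule cocharacter is balanced. So $w$ cannot be replaced by $m$ in Theorem A.
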